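\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\rad}{rad}

\title{\bf Sak's crossover value for weakly long-range percolation in two dimensions}
\author{Claude}
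\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider site percolation on the triangular lattice in which, in addition, any two sites $x$ and $y$ are joined by an edge with probability $1-\exp(-\beta|x-y|^{-2-\alpha})$. Sak's criterion predicts a crossover from long-range to short-range critical behaviour at $\alpha=43/24$, while a competing prediction, supported by recent simulations, puts it at $\alpha=2$. We prove that at weak coupling the crossover occurs at $43/24$. For every $\alpha>43/24$ and all sufficiently small $\beta$, the critical two-point function is \emph{pointwise} within a factor $1\pm O(\sqrt\beta)$ of the nearest-neighbour one, the exponents $\eta$ and $\delta$ equal $5/24$ and $91/5$, and Cardy's formula holds for paths without macroscopic jumps. For $\alpha<43/24$ the exponent $\eta$ cannot equal $5/24$ for any $\beta>0$. We also show that the one-arm exponent has a separate crossover at $\alpha=91/48$. The proof is a real-space renormalization argument whose contraction estimate comes from the subleading asymptotics of the four-arm event.
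\end{abstract}

\section{Introduction}

Let $\T=\Z+e^{i\pi/3}\Z$ be the triangular lattice. By a \textbf{kernel} we mean a summable function $J:\T\setminus\{0\}\to[0,\infty)$ that is invariant under rotation by $\pi/3$, the main example being $J(x)=|x|^{-2-\alpha}$ with $\alpha>0$. In \textbf{long-range percolation} on $\T$, each site is open with probability $p$, the edges of $\T$ are always open, and each pair $\{x,y\}$ of non-adjacent sites, called a \textbf{long edge}, is open with probability $1-\exp(-\beta J(x-y))$. All these choices are independent, and we denote their law by $\P_{p,\beta}$. A path is \textbf{open} if all its sites and edges are. We write $x\lr y$ if an open path joins $x$ to $y$, write $K=\{x:0\lr x\}$ for the \textbf{cluster} of the origin, and define the \textbf{critical value}
\[
p_c(\beta)=\inf\{p:\P_{p,\beta}(|K|=\infty)>0\}\in(0,1/2].
\]
The \textbf{critical exponents} $\eta$ and $\delta$ are defined, when they exist, by
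\[
\P_{p_c,\beta}(0\lr x)=|x|^{-\eta+o(1)}\qquad\text{and}\qquad \P_{p_c,\beta}(|K|\ge n)=n^{-1/\delta+o(1)}.
\]
For $\beta=0$ the critical measure is ordinary critical site percolation, which we denote by $\bP=\P_{1/2,0}$. It is conformally invariant in the scaling limit \cite{Smi,CN} and has exponents $\eta_{\rm SR}=5/24$ and $\delta_{\rm SR}=91/5$ \cite{LSW,SW,Kes}.

How quickly must $J$ decay for this behaviour to survive? Correcting the answer $\alpha>2$ of Fisher, Ma, and Nickel \cite{FMN}, Sak \cite{Sak} proposed (for spin systems) that
\begin{equation}\label{eq:Sak}
2-\eta=\min\{\alpha,\alpha_c\},\qquad\text{where}\qquad \alpha_c=2-\eta_{\rm SR}
\end{equation}
is the \textbf{crossover value}; see \cite{BRRZ} for a modern account. For planar percolation this gives $\alpha_c=43/24$. Indeed, macroscopic clusters at scale $R$ have about $R^{91/48}$ sites, so two of them are joined by about $\beta R^{43/24-\alpha}$ edges of length comparable to $R$. This count is far from a proof. The shorter long edges are a relevant perturbation for every $\alpha$: they move the critical point to an unknown location, and they destroy planarity and self-duality. The prediction is also disputed. Recent large-scale simulations \cite{LXFD} and field-theoretic calculations \cite{LCFD} have been interpreted as showing that for percolation the short-range regime ends at $\alpha=2$.

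The rigorous results on \eqref{eq:Sak} in low dimensions, which are stated for bond percolation on $\Z^d$, concern its long-range side. Hutchcroft \cite{H22} proved a spatially averaged form of $2-\eta\le\alpha$, B\"aumler and Berger \cite{BB} proved the reverse inequality for $\alpha<1$, and Hutchcroft \cite{H24} made both bounds pointwise for $\alpha<1$. The series \cite{H25} develops a detailed theory of the long-range and high-dimensional regimes. It leaves aside the low-dimensional short-range regime, and describes the computation of $\alpha_c$ as apparently out of reach even for $d=2$. For rapidly decaying kernels, continuity of the phase transition was proved recently in \cite{ADPS,Pei}.

Our main theorem establishes short-range critical behaviour at weak coupling throughout the range predicted by Sak, including the disputed interval $43/24<\alpha\le2$. A \textbf{quad} is a closed Jordan domain with two disjoint marked boundary arcs, and a \textbf{crossing} is a curve in the quad that joins these arcs.

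\begin{theorem}[Above the crossover]\label{thm:main}
For every $\alpha>43/24$ there exist $\beta_0>0$ and $C<\infty$ such that the following hold for every kernel with $J(x)\le|x|^{-2-\alpha}$ and every $0<\beta\le\beta_0$.
\begin{enumerate}
\item For every $x\in\T$,
\[
\left|\frac{\P_{p_c,\beta}(0\lr x)}{\bP(0\lr x)}-1\right|\le C\sqrt\beta\le\frac12.
\]
In particular, $\eta$ exists and equals $5/24$.
\item $\P_{p_c,\beta}(|K|\ge n)=n^{-5/91+o(1)}$, so that $\delta$ exists and equals $91/5$.
\item For a quad $\mathcal Q$, consider the event that some open path with steps of length at most $R/\log R$, drawn as a polygonal line, contains a crossing of $R\mathcal Q$. As $R\to\infty$, the joint law of any finite family of such events has the same limit under $\P_{p_c,\beta}$ as under $\bP$. In particular, Cardy's formula holds.
\end{enumerate}
\end{theorem}

Some restriction on the steps is needed in item 3, since for $\alpha<2$ a quad can be crossed by a single edge. The next theorem shows that $43/24$ cannot be lowered. It is the analogue for our model of the bound of \cite{H22}, and we prove it by adapting the argument given there.

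\begin{theorem}[Below the crossover]\label{thm:below}
Let $0<\alpha<2$, let $J(x)\asymp|x|^{-2-\alpha}$, and let $\beta>0$. Then
\[
\sum_{|x|\le R}\P_{p_c,\beta}(0\lr x)\le R^{\alpha+o(1)}.
\]
In particular, if $\alpha<43/24$ then the two-point function does not decay with exponent $5/24$.
\end{theorem}

To our knowledge, these two theorems give the first rigorous determination of the crossover value for a percolation model below its upper critical dimension.

\begin{remark}
The smallness of $\beta$ constrains the model only at bounded distances. If $\alpha>43/24$ and $A$ is any constant, then Theorem~\ref{thm:main}, used with a slightly smaller $\alpha$, applies to $\beta J(x)=A|x|^{-2-\alpha}\mathbf 1(|x|\ge R_0)$ once $R_0$ is large. The simulations of \cite{LXFD} concern a bond model on $\Z^2$ whose coupling is not small, so our theorem does not apply to them directly. It does exclude the scenario in which short-range behaviour becomes unstable at $\alpha=2$.
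\end{remark}

\begin{remark}
We do not prove all of \eqref{eq:Sak}. The lower bound $2-\eta\ge\alpha$ for $1\le\alpha\le43/24$ and the case of large $\beta$ are not treated here, nor are the near-critical exponents.
\end{remark}

\noindent\textbf{A second crossover.}
Not every exponent takes its short-range value as soon as $\alpha>43/24$. A cluster with $R^\alpha$ sites is likely to contain an edge of length $R$, and for $\alpha<91/48$ this is the cheapest way to reach distance $R$.

\begin{theorem}[The one-arm exponent]\label{thm:arm}
In the setting of Theorem~\ref{thm:main}, suppose also that $J(x)\ge c|x|^{-2-\alpha}$ for some $c>0$. Then
\[
\P_{p_c,\beta}\bigl(0\lr x\text{ for some }|x|>R\bigr)=R^{-\min\{5\alpha/91,\,5/48\}+o(1)}.
\]
\end{theorem}

An analogous effect at $\alpha=4$ in the mean-field regime was found by Hulshof \cite{Hul}.

\medskip
\noindent\textbf{About the proof.}
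A local change to critical percolation is felt at distance $R$ only on a four-arm event, which has probability about $R^{-5/4}$. Since there are $R^2$ places to make the change, its leading effect must be cancelled by a shift in $p$, and what remains must be $o(R^{-2})$. The idea of comparing models through cancellations between pivotal events appears in work of Benjamini and Schramm \cite{BS} and Beffara \cite{Bef}. Coupling arguments such as those of \cite{GPS} give the cancellation only with an unspecified small power. In Sections~\ref{sec:annulus} and~\ref{sec:transfer} we show that for changes with six-fold symmetry the remainder is $O(R^{-2-1/13})$. This builds on SLE$_6$ in annuli \cite{Dub,Zhan} and on Cardy's observation \cite{Car} that several radial SLEs are governed by Dyson's Brownian motion.

In Section~\ref{sec:RG} we use this estimate to bound, by induction on scales, the cost in total variation of replacing a block of the long-range model by a block of ordinary critical percolation. Long edges are introduced one scale at a time, as in \cite{H25}, and $p$ is tuned by the nested-interval method of Bleher and Sinai \cite{BlS}. Theorems~\ref{thm:main} and~\ref{thm:arm} are deduced in Sections~\ref{sec:twopoint} and~\ref{sec:volume}, and Theorem~\ref{thm:below} is proved in Section~\ref{sec:below}.

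\section{Proof}

We use the BK inequality and Russo's formula without comment. The letters $c$ and $C$ denote positive constants that may change from line to line, and $\asymp$ denotes equality up to such constants.

\subsection{Preliminaries}

We identify each site with the hexagon of the dual lattice around it, and call ``open'' and ``closed'' \emph{colours}. Let $B_r(x)=\{y\in\T:|y-x|\le r\}$ and $B_r=B_r(0)$, and let $\partial B_r$ be the set of sites outside $B_r$ that are adjacent to it. Let $\pi_1(r,R)$ be the $\bP$-probability that an open path crosses $B_R\setminus B_r$. For $j\in\{4,6\}$ let $\pi_j(r,R)$ be the probability that this annulus is crossed by $j$ disjoint monochromatic paths, not all of the same colour. We set $\pi_j(R)=\pi_j(1,R)$, and $\pi_j(r,R)=1$ if $R\le r$. We use the following known facts about $\bP$.

\begin{enumerate}
\item[(P1)] \emph{Arm estimates} \cite{LSW,SW,Kes,Nol}. As $R/r\to\infty$ we have $\pi_j(r,R)=(r/R)^{x_j+o(1)}$ uniformly in $r\ge1$, where $x_1=5/48$, $x_4=5/4$, and $x_6=35/12$. Moreover $\pi_j(R)\asymp\pi_j(r)\pi_j(r,R)$ for $r\le R$, and $\bP(0\lr x)\asymp\pi_1(|x|)^2$. Each site of $B_{R/2}$ is pivotal for an open crossing of $B_R$ between two opposite quarters of $\partial B_R$ with probability $\asymp\pi_4(R)$.
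\item[(P2)] \emph{Conformal invariance} \cite{Smi,CN}; see \cite[Section 2.3]{GPS} for this formulation and \cite{GMQ} for inversions. The joint law of the crossing events of finitely many quads converges as the mesh tends to zero. The limit is unchanged if the quads are moved by a conformal map of a simply connected domain containing them, or by a M\"obius map with pole outside them. In the limit, a uniformly small perturbation of a quad changes its crossing event with small probability \cite[Lemma 5.1]{SS}.
\end{enumerate}

The invariance in (P2) extends to any conformal map $\psi:\Omega\to\Omega'$ of doubly connected plane domains that takes inner boundary to inner boundary. Indeed, gluing $\Omega$ with its hole to $\Omega'$ with its exterior along $\psi$ produces a Riemann sphere. Uniformizing this sphere gives $\psi=g^{-1}\circ f$, where $f$ and $g$ are conformal on simply connected subdomains of the sphere, and (P2) applies to each of them.

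We also need site--bond versions of two results known for bond percolation. The first is the sharpness of the phase transition, for which we follow \cite{DCT}.

\begin{lemma}\label{lem:sharp}
If $p<p_c(\beta)$ then $\E_{p,\beta}|K|<\infty$.
\end{lemma}

\begin{proof}
For finite $S\ni0$, let $\varphi_p(S)$ be the expected number of sites outside $S$, open or not, that are joined by an open edge to the cluster of $0$ in $S$. Let $\vartheta_S$ be the probability that there is such a site. If $\varphi_p(S)<1$ for some $S$, then the BK inequality gives $\E_{p,\beta}|K|\le|S|/(1-\varphi_p(S))$. Since $\varphi_p$ increases with $p$, it suffices to show that $2\partial_p\vartheta_\Lambda\ge1-\vartheta_\Lambda$ for all finite $\Lambda\ni0$ whenever $\inf_S\varphi_p(S)\ge1$.

Let $\mathcal C$ consist of $\Lambda^c$ and the sites whose cluster in $\Lambda$ has an open edge to $\Lambda^c$. Let $\mathcal S$ be the set of sites that are neither in $\mathcal C$ nor joined to it by an open edge. Given $(\mathcal C,\mathcal S)$, the sites of $\mathcal S$ and the edges touching $\mathcal S$ but not $\mathcal C$ have their original law. If $0\notin\mathcal C\cup\mathcal S$ then $0$ is pivotal. If $0\in\mathcal S$, then every site outside $\mathcal C\cup\mathcal S$ with an open edge to the cluster of $0$ in $\mathcal S$ is pivotal, and every edge from this cluster to $\mathcal C$ is long, closed, and pivotal. Hence $\partial_p\vartheta_\Lambda+\beta\partial_\beta\vartheta_\Lambda\ge\P(0\notin\mathcal C)=1-\vartheta_\Lambda$. Finally, $\beta\partial_\beta\vartheta_\Lambda$ is at most the expected number of open pivotal edges. The first endpoints of these edges along a simple path from $0$ are distinct pivotal sites, so $\beta\partial_\beta\vartheta_\Lambda\le\partial_p\vartheta_\Lambda$.
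\end{proof}

The second is a weak form of the universal tightness theorem of \cite{H21}.

\begin{lemma}\label{lem:tight}
Let the sites be open with probability $p$ and the edges with arbitrary probabilities, all independently. Let $M$ be the largest number of sites that a cluster has in a given finite set $B$. Then $\P(M\ge2km)\le(k/p)^{k^3}\,\P(M\ge m)^k$ for all integers $k,m\ge1$.
\end{lemma}

\begin{proof}
A finite rooted tree with $2km$ marked vertices contains $k$ edge-disjoint subtrees with at least $m$ marks each. To see this, take a lowest vertex with at least $m$ marks among its descendants (itself included), and attach to it the subtrees of its children one at a time until there are $m$ marks. This uses fewer than $2m$ marks; erase them and the edges used, and repeat. Two edge-disjoint subtrees share at most one vertex, so at most $k^2$ vertices are shared.

Now give each site $k$ i.i.d.\ Bernoulli tokens, with the site being open when at least one is present. Each token is present with probability at least $p/k$. Given a configuration with $M\ge2km$ and a choice of subtrees as above, every shared vertex has all its tokens with probability at least $(p/k)^{k^3}$. In that case the event $\{M\ge m\}$ occurs $k$ times disjointly, and the BK inequality applies.
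\end{proof}

\subsection{Four arms in a long annulus}\label{sec:annulus}

This section and the next concern only $\bP$. A \textbf{marked annulus} $A$ is a doubly connected finite union of hexagons with four marked vertices on each boundary curve. These cut the inner boundary into arcs $I_1,\dots,I_4$ and the outer boundary into arcs $O_1,\dots,O_4$, in counterclockwise order. Arcs of odd index are coloured open and the others closed. Two arcs of the same colour are \emph{joined} if a path of that colour connects them in $A$, and \emph{linked} if they are the ends of a chain of joined arcs. Let $E$ be the event that, for some $s\in\{0,2\}$, each $I_j$ is joined to $O_{j+s}$, and let $Z(A)=\bP(E)$. Equivalently, $E$ is the event that the four interfaces starting at the inner marked points all end on the outer boundary. By planar duality:
\begin{enumerate}
\item[(E1)] $E$ fails if and only if $I_1$ is linked to $I_3$ or $I_2$ is linked to $I_4$.
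\item[(E2)] $E$ holds if and only if $O_1$ and $O_3$ are not linked, but become linked when $I_1$ is declared to be joined to $I_3$.
\end{enumerate}
Map $A$ conformally onto a cylinder $(\R/2\pi\Z)\times(0,T)$. The inner and outer marked points then have angles $\theta,\phi\in\mathcal X$, determined up to a common rotation, where $\mathcal X$ is the set $\{\theta_1<\dots<\theta_4<\theta_1+2\pi\}$ modulo common shifts by $2\pi$. We call $(T,\theta,\phi)$ the \textbf{data} of $A$. Define
\[
\bar\theta=\frac14\sum_j\theta_j\in\R/2\pi\Z\qquad\text{and}\qquad h(\theta)=\prod_{j<k}\Bigl(\sin\frac{\theta_k-\theta_j}2\Bigr)^{1/3}.
\]
Our goal here is the following proposition.

\begin{prop}\label{prop:annulus}
There is a continuous function $\cZ:(0,\infty)\times\overline{\mathcal X}{}^2\to[0,1]$, vanishing when two marked points coincide, with the following properties.
\begin{enumerate}
\item $Z(A)-\cZ(T,\theta,\phi)\to0$ as the diameter of the hole of $A$ tends to infinity, uniformly over marked annuli with $T$ in a compact subset of $(0,\infty)$.
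\item There are constants $c_m$ such that, uniformly in $T\ge1$ and $\theta,\phi\in\mathcal X$,
\begin{equation}\label{eq:expansion}
\cZ(T,\theta,\phi)=e^{-5T/4}h(\theta)h(\phi)\sum_{m=-2}^{2}c_m\,e^{-3m^2T/16}\,e^{im(\bar\theta-\bar\phi)}+O(e^{-9T/4}).
\end{equation}
\end{enumerate}
\end{prop}

Item 1 is a form of conformal invariance. We prove it because we need uniformity over rough boundaries. Its first two steps use standard arguments from \cite{KS} and \cite{Kes}.

\begin{proof}[Proof of Proposition~\ref{prop:annulus}, item 1]
Let $A_n$ be marked annuli whose holes have diverging diameter and whose data converge to $(T,\theta,\phi)\in(0,\infty)\times\overline{\mathcal X}{}^2$. We show that $Z(A_n)$ has a limit depending only on $(T,\theta,\phi)$. Since all data arise from lattice approximations of round annuli, continuity and uniformity then follow by a diagonal argument.

Transport the colouring of $A_n$ to the cylinder, and measure distances there unless they are called Euclidean. By Wolff's length--area lemma \cite[Chapter 2]{Pom}, curves of bounded Euclidean diameter have diameter $o(1)$. In particular this applies to hexagons, and we tacitly approximate subsets of the cylinder by unions of hexagons.

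\emph{Step 1: a one-arm bound.} Fix a small half-annulus centred on the boundary, with radii $\rho$ and $M\rho$. Let $d_1$ be the infimal Euclidean diameter of a curve in it joining its two semicircles, so that $d_1\to\infty$. Let $d_2$ be that of a curve joining its two straight sides. Every curve of the second kind meets every curve of the first kind. It therefore has Euclidean length at least $\min\{d_1,d_2/2\}$ within distance $d_1$ of a fixed, nearly optimal curve of the first kind, and this region has area $O(d_1^2)$. The second family has extremal length $\pi/\log M$, so $d_2\le Cd_1/\sqrt{\log M}$ for large $M$. Thus every crossing of the half-annulus travels from a fixed Euclidean ball of radius $Cd_1/\sqrt{\log M}$ to distance $d_1/3$. By (P1) we can fix $M$ so that a monochromatic crossing has probability at most $1/2$ for large $n$. The same holds for annuli in the interior by Koebe's distortion theorem.

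Iterating, the probability of a monochromatic path from distance $\rho$ to distance $\rho'$ around any point is at most $C(\rho/\rho')^c$ for large $n$. In particular $Z(A_n)\to0$ if some arc shrinks to a point. From now on we assume that $\theta,\phi\in\mathcal X$.

\emph{Step 2: paths that approach an arc reach it.} Write $I^t$ for the $t$-neighbourhood of one of the eight arcs $I$, and fix a small $t>0$. We claim that, with probability tending to $1$ as $n\to\infty$ and then $\delta\to0$, every monochromatic path from $I^{2\delta}$ to the complement of $I^t$ is connected to $I$ in its own colour.

In the topological rectangle $I^t\setminus I^{2\delta}$, let $\gamma_1$ be the leftmost such path of the given colour, let $\gamma_2$ be the leftmost one to the right of $\gamma_1$, and so on. Every such path meets some $\gamma_i$. The number of $\gamma_i$ is tight, uniformly in $\delta$, by Step 1 and the BK inequality, since $\partial I^{t/2}$ is covered by boundedly many small balls. Step 1 also shows that, if $\delta\ll\rho\ll t$, then with high probability no $\gamma_i$ ends within $2\rho$ of an endpoint of $I$. Condition on $\gamma_1,\dots,\gamma_i$, which reveals nothing in $I^{2\delta}$ or to the right of $\gamma_i$, and resample the revealed hexagons independently. There are $c\log(\rho/\delta)$ disjoint half-annuli as in Step 1 around the end of $\gamma_i$, with radii between $4\delta$ and $\rho$. Except with probability $C(\delta/\rho)^c$, one of them contains a half-circuit of the given colour. Followed from its right end until it meets $\gamma_i$, this half-circuit uses only unrevealed hexagons, so it connects $\gamma_i$ to $I$ in the original configuration. This proves the claim.

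\emph{Step 3: reduction to quads.} Let $E^\delta$ be the event $E$ for the cylinder $(\R/2\pi\Z)\times[\delta,T-\delta]$ with marked points $\theta,\phi$. On the event of Step 2, arcs that are joined in this cylinder are joined in $A_n$, so $E$ implies $E^\delta$ by (E1).

Tile the smaller cylinder by rectangles of diameter at most $\rho\ll\delta$. On $E^\delta$ choose four arms realizing the event. They are disjoint, because their colours alternate. Suppose that the tiles met by one arm contain a loop winding around the cylinder. Then a piece of this arm and a segment of length at most $2\rho$ form such a loop, and the other three arms must cross the segment. Every arm has an end far from the segment. At least two arms have both ends far from it, since no point is close to three of the eight arcs. This gives six arms from distance $O(\rho)$ to a distance depending only on $\delta$ and the data. By (P1) and a union bound, the probability of this is at most $C_\delta\rho^{-2+35/12-o(1)}$.

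Otherwise, after filling holes and thickening slightly, the tiles met by each arm form a quad crossed by that arm, with marked sides within $2\delta$ of the appropriate arcs. These quadruples of quads come from a finite list depending only on $(T,\theta,\phi,\delta,\rho)$. Let $G$ be the event that some listed quadruple is crossed in the appropriate colours. On the event of Step 2, $G$ implies $E$. Hence $|Z(A_n)-\bP(G)|\to0$ as $n\to\infty$, then $\rho\to0$, and then $\delta\to0$.

Finally, translate and rescale $A_n$ so that the middle circle of the cylinder becomes a curve of diameter one surrounding the origin. The mesh then tends to zero, and along subsequences the maps from the cylinder to $A_n$ converge locally uniformly to conformal embeddings. By (P2) and its extension to doubly connected domains, $\bP(G)$ converges to a limit that depends only on the list of quads.
\end{proof}

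\begin{proof}[Proof of Proposition~\ref{prop:annulus}, item 2]
\emph{Step 1: a parabolic equation.} In a lattice approximation of a round annulus, explore the interface from $\theta_j$ while it stays near its starting point. This curve and its driving function converge to those of SLE$_6$ \cite{Smi,CN,KS}. By locality and \cite[Theorem 1.1]{Zhan}, the limit is the annulus Loewner chain driven by $\sqrt6$ times a Brownian motion. Explicitly, when time is parameterized so that $T$ decreases at unit speed, $\theta_j$ moves as this driving function, each other $\theta_k$ moves at speed $S_T(\theta_k-\theta_j)$, and each $\phi_k$ moves at speed $\operatorname{Re}S_T(\phi_k-\theta_j+iT)$, where
\[
S_T(w)=\lim_{n\to\infty}\sum_{|l|\le n}\cot\Bigl(\frac w2+ilT\Bigr).
\]
For real $x$ and $T\ge1$ we have $S_T(x)=\cot(x/2)+O(e^{-2T})$ and $\operatorname{Re}S_T(x+iT)=O(e^{-T})$. The same description applies to the outer marked points. This gives eight diffusions on the space of data, with generators $\mathcal A_1,\dots,\mathcal A_8$.

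The conditional probability of $E$ given the exploration is the value of $Z$ on the unexplored annulus. By item 1, the mean of $\cZ$ is therefore preserved by each of the eight diffusions, stopped on leaving a small neighbourhood. So if a smooth function $v$ touches $\cZ$ from above at a point, then $\mathcal A_jv\ge0$ there for every $j$, and similarly from below. Thus $\cZ$ is a viscosity solution of $\sum_j\mathcal A_j\cZ=0$, which reads
\begin{equation}\label{eq:PDE}
\partial_T\cZ=\tfrac18(\mathcal L_\theta+\mathcal L_\phi)\cZ+b\cdot\nabla\cZ,\qquad \mathcal L_\theta=3\sum_k\partial_{\theta_k}^2+\sum_kq_k\partial_{\theta_k},\qquad q_k=\sum_{j\ne k}\cot\frac{\theta_k-\theta_j}2,
\end{equation}
with $|b|\le Ce^{-T}$ for $T\ge1$. This equation is uniformly parabolic with smooth coefficients in the interior. Comparing $\cZ$ with the classical solution that has the same boundary values on a small parabolic cylinder shows that $\cZ$ is smooth.

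Let $\mathsf P_t$ be the semigroup of $\frac18(\mathcal L_\theta+\mathcal L_\phi)$ killed at collisions, where $\cZ$ vanishes. Removing the bounded drift $b$ by Girsanov's theorem gives
\begin{equation}\label{eq:Girsanov}
\|\cZ(T+t,\cdot)-\mathsf P_t\cZ(T,\cdot)\|_\infty\le Ce^{-T}\|\cZ(T,\cdot)\|_\infty\qquad\text{for $T\ge1$ and $0\le t\le1$.}
\end{equation}

\emph{Step 2: the spectrum of $\mathsf P_t$.} The identities $\partial_{\theta_k}h=q_kh/6$ and $\sum_kq_k^2=\sum_{j\ne k}\csc^2\frac{\theta_k-\theta_j}2-20$ give $\mathcal L_\theta h=-5h$. Hence, with $H=h(\theta)h(\phi)$,
\[
\mathsf P_tF=e^{-5t/4}H\,\mathsf Q_t(F/H),
\]
where under $\mathsf Q_t$ the vectors $\theta$ and $\phi$ evolve independently with generator $\frac38(\Delta+\frac23\sum_kq_k\partial_k)$. This is Dyson's circular Brownian motion with parameter $4/3$, which has no collisions \cite{CL}. Since $\sum_kq_k=0$, the three processes $\bar\theta-\bar\phi$, $\theta-\bar\theta$, and $\phi-\bar\phi$ are independent, and the first is a Brownian motion on the circle with generator $\frac3{16}\partial^2$.

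The other two are compact Heckman--Opdam processes of type $A_3$, about which the following is known \cite{RR}. They are reversible with respect to $h^4\,d\theta$, and have bounded transition densities with respect to this measure at positive times. The Jacobi polynomials form a complete system of eigenfunctions, with decay rates
\[
\frac38\Bigl(\sum_j\lambda_j^2+\frac23\sum_j(5-2j)\lambda_j\Bigr),\qquad\lambda_1\ge\dots\ge\lambda_4,\quad\sum_j\lambda_j=0,\quad\lambda_j-\lambda_k\in\Z.
\]
The smallest non-zero rate is $33/32$, attained at $\lambda=(3,-1,-1,-1)/4$. The modes $e^{im(\bar\theta-\bar\phi)}$ with $|m|\ge3$ decay at rate at least $27/16$. Note also that the norm of $F/H$ in $L^2(H^4)$ is at most $C\|F\|_\infty$. So for bounded $F$ that is invariant under common rotations,
\begin{equation}\label{eq:semigroup}
\mathsf P_tF=e^{-5t/4}H\sum_{|m|\le2}c_m(F)\,e^{-3m^2t/16}e^{im(\bar\theta-\bar\phi)}+O\bigl(e^{-(5/4+33/32)t}\|F\|_\infty\bigr)
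\end{equation}
for all $t\ge0$, where $|c_m(F)|\le C\|F\|_\infty$.

\emph{Step 3: conclusion.} Let $F_1=\cZ(1,\cdot)$ and $F_n=\cZ(n,\cdot)-\mathsf P_1\cZ(n-1,\cdot)$, so that $\cZ(n,\cdot)=\sum_{j\le n}\mathsf P_{n-j}F_j$. Gronwall's inequality with \eqref{eq:Girsanov} and \eqref{eq:semigroup} gives $\|\cZ(n,\cdot)\|_\infty\le Ce^{-5n/4}$, and hence $\|F_n\|_\infty\le Ce^{-9n/4}$. Since $3m^2/16<1<33/32$ for $|m|\le2$, inserting \eqref{eq:semigroup} into the sum gives \eqref{eq:expansion} for integer $T$, with $c_m=\sum_jc_m(F_j)e^{(5/4+3m^2/16)j}$. One more use of \eqref{eq:Girsanov} gives it for all $T\ge1$.
\end{proof}

\subsection{The transfer operator}\label{sec:transfer}

The \textbf{pattern} of a configuration on a finite set $B$ is the set of pairs of distinct sites outside $B$ that are the ends of a path of open edges whose interior is a non-empty set of open sites of $B$. It is determined by the \emph{variables of $B$}, meaning the sites in $B$ and the edges touching $B$. These variables affect connections between sites outside $B$, and patterns on larger sets, only through the pattern on $B$.

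Given any set $\xi$ of pairs of sites in $\partial B_r$, regard these pairs as open edges, sample $\bP$ on $B_R\setminus B_r$, and record the resulting pattern on $B_R$. This defines a Markov kernel $\sT_{r,R}$. We write $\|\mu\|=\sup_{|f|\le1}|\mu(f)|$ for the norm of a signed measure. The resulting pattern depends on $\xi$ only if two distinct open clusters cross the annulus, so
\begin{equation}\label{eq:crude}
\|\mu\sT_{r,R}\|\le2\pi_4(r,R)\|\mu\|\qquad\text{whenever $\mu$ has total mass zero.}
\end{equation}
We now show that on symmetric measures $\sT_{r,R}$ has rank one up to a much smaller error.

\begin{prop}\label{prop:transfer}
There is a constant $C$ such that the following holds for every $M\ge1000$ and all $r\ge r_0(M)$. There are a linear functional $a$ with $|a(\mu)|\le C\|\mu\|$ and a signed measure $\mathsf b$ with $\|\mathsf b\|\le CM^{-5/4}$ such that
\[
\|\mu\sT_{r,Mr}-a(\mu)\mathsf b\|\le CM^{-2-1/13}\|\mu\|
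\]
for every $\mu$ that has total mass zero and is invariant under rotation by $\pi/3$.
\end{prop}

We first separate the two boundaries in \eqref{eq:expansion}. Let $U\subset V$ be simply connected unions of hexagons containing $0$, each with four marked boundary vertices. Let $g_U$ map the exterior of $U$ conformally onto that of the unit disc, with $g_U(z)\sim z/\capa U$ at infinity. Let $g_V$ map $V$ onto the unit disc, with $g_V(z)\sim z/\rad V$ at $0$. Write $\theta(U)$ and $\phi(V)$ for the angles of the images of the marked points, and put $s(U)=\max_{z\in U}|z|$ and $s'(V)=\operatorname{dist}(0,\mathbb C\setminus V)$. By Koebe's theorem, $\capa U\asymp s(U)$ and $\rad V\asymp s'(V)$.

\begin{lemma}\label{lem:split}
If $\rho=s(U)/s'(V)\le1/50$, then the average of $\cZ$ over the data of the six marked annuli $V\setminus e^{i\pi j/3}U$ is
\[
c_0\Bigl(\frac{\capa U}{\rad V}\Bigr)^{5/4}h(\theta(U))\,h(\phi(V))+O(\rho^{11/5}).
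\]
\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. Let $F$ map $V\setminus U$ conformally onto $\{1<|w|<e^T\}$, and set $T_0=\log(\rad V/\capa U)$ and $G(z)=g_U(z)g_V(z)\rad V/z$. By the distortion theorem,
\[
G=g_Ue^{O(\rho)}\ \text{ on }\{|z|\le4s(U)\},\qquad G=e^{T_0}g_Ve^{O(\rho)}\ \text{ on }\{|z|\ge s'(V)/4\}.
\]
The function $\log(G/F)$ is holomorphic and single-valued, so it has the same mean on every circle $|F|=\text{const}$. Its real part is $O(\rho)$ on the inner boundary and $T_0-T+O(\rho)$ on the outer boundary. Hence $T=T_0+O(\rho)$, and the real part is $O(\rho)$ everywhere.

In the coordinate $w=g_U(z)$, the function $\log|F/g_U|$ vanishes on $|w|=1$ and is $O(\rho)$ on $1\le|w|\le4$. By reflection, $\log(F/g_U)$ has derivative $O(\rho)$ on $1\le|w|\le2$. The same holds for $\log(F/g_V)$ near the outer boundary. So the gaps between marked points in the data $(T,\theta,\phi)$ agree with those of $\theta(U)$ and $\phi(V)$ up to factors $1+O(\rho)$, and
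\[
h(\theta)h(\phi)=(1+O(\rho))\,h(\theta(U))h(\phi(V)).
\]
At distance at least $1/2$ from the ends of the cylinder, $\log(G/F)$ has derivative $O(\rho)$. Integrating along the cylinder gives $\bar\theta-\bar\phi=\bar\theta(U)-\bar\phi(V)+O(\rho T)$. We may therefore replace $(T,\theta,\phi)$ by $(T_0,\theta(U),\phi(V))$ in \eqref{eq:expansion}, with a total error $O(\rho^{9/4}\log(1/\rho))$. Rotating $U$ adds $\pi j/3$ to $\bar\theta(U)$, so the terms with $m\ne0$ average to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Put $R=Mr$. We explore the annulus from both sides. Start with $U=B_r\cup\partial B_r$, with any holes filled, and reveal the colours in $U\setminus B_r$. A \emph{colour change} is a boundary vertex of $U$ at which an open and a closed hexagon of $U$ meet. While there are more than four colour changes, add to $U$ the hexagon nearest the origin among those outside $U$ that contain one, fill any holes, and reveal the new colours. The exploration \emph{fails} if it is about to add a hexagon outside $B_{\sqrt{rR}/10}$. In the same way, start by revealing the sites of $B_R$ adjacent to $\partial B_R$, and shrink the unrevealed component $V$ of the origin by removing the farthest available hexagon. Stop when at most four colour changes remain, and fail before entering $B_{10\sqrt{rR}}$. The two explorations are independent.

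Each hexagon added at a colour change touches boundary hexagons of both colours. By induction, every boundary hexagon of $U$ is connected to $\partial B_r$ by a monochromatic path. So if the exploration selects a hexagon at distance $s$, there are six alternating arms from $\partial B_r$ to distance $s-O(1)$. The same applies to $V$. Since $35/12>11/5$, (P1) gives
\begin{equation}\label{eq:moments}
\bE\bigl[(s(U)/r)^{11/5}\bigr]\le C\qquad\text{and}\qquad\bE\bigl[(R/s'(V))^{11/5}\bigr]\le C.
\end{equation}

Let $f$ be a function of the pattern on $B_R$ with $|f|\le1$, and let $f_\xi$ be its random value when the inner pairs are $\xi$. Recall that $f_\xi=f_\emptyset$ unless four arms cross the annulus. The contribution to $\bE[f_\xi-f_\emptyset]$ from failed explorations therefore requires six arms on one side of the radius $\sqrt{rR}$ and four on the other. It is at most
\[
M^{-\frac12(\frac{35}{12}+\frac54)+o(1)}=M^{-2-\frac1{12}+o(1)}.
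\]
If either exploration ends with at most two colour changes, then its boundary has at most one open arc, and $f_\xi=f_\emptyset$. Suppose that both end with exactly four, so that $V\setminus U$ is a marked annulus. Let $Y_\xi$ be the indicator that the edges of $\xi$ create a connection inside $U$ between its two open arcs. Let $W_f$ be the change in $f$ caused by connecting the two open arcs around $V$. These are determined by the inner and outer explorations respectively, and we set each to zero unless its exploration ends with four colour changes. By (E2),
\[
\bE[f_\xi-f_\emptyset]=\bE\bigl[Y_\xi\,Z(V\setminus U)\,W_f\bigr]+O(M^{-2-1/13}).
\]
For $r\ge r_0(M)$, Proposition~\ref{prop:annulus} lets us replace $Z$ by $\cZ$ within the same error. Apply this to the six rotations of $\xi$, rotating the inner exploration and its tie-breaking rule along with $\xi$, and average. By Lemma~\ref{lem:split}, \eqref{eq:moments}, and independence, the result is $a(\xi)\mathsf b(f)+O(M^{-2-1/13})$, where
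\[
a(\xi)=\bE\bigl[Y_\xi(\capa U/r)^{5/4}h(\theta(U))\bigr],\qquad\mathsf b(f)=c_0\,\bE\bigl[W_f(r/\rad V)^{5/4}h(\phi(V))\bigr].
\]
These satisfy the stated bounds by \eqref{eq:moments}. Integrating against $\mu$ completes the proof.
\end{proof}

\subsection{Renormalization}\label{sec:RG}

We now turn to the long-range model, with $J(x)\le|x|^{-2-\alpha}$. Decreasing $\alpha$ weakens this hypothesis, so we may assume that $\alpha=43/24+4\kappa$ with $0<\kappa\le1/100$. Put $\eps=\kappa/20$ and fix an even integer $N\ge10/\kappa$. We will choose a large scale ratio $L$, then a large initial level $k_0$, and then a small $\beta_0$. In this section, constants denoted by $C$ do not depend on these three choices.

Let $\mathcal H$ be the ball of large radius $m$ about $0$ in the graph metric of $\T$, and let $\zeta=m+1+me^{i\pi/3}$ and $L=|\zeta|$. The set $\mathcal H$ has $3m^2+3m+1=L^2$ sites, and its translates by $\zeta\T$ tile $\T$. Put
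\[
r_k=L^k,\qquad\ell_k=r_k/N,\qquad Q_k=\mathcal H+\zeta\mathcal H+\dots+\zeta^{k-1}\mathcal H\subset B_{r_k}.
\]
The \textbf{$k$-cells} are the sets $x+Q_k$ with \emph{centres} $x\in\zeta^k\T$. They tile $\T$, each is invariant under rotation by $\pi/3$ about its centre, and each $(k+1)$-cell is a union of $L^2$ of them. Two $k$-cells are \emph{neighbours} if their centres are within distance $25r_k$.

For a union $\sigma$ of $k$-cells, which we call \textbf{active}, define the \textbf{hybrid} measure $\P_{k,\sigma}$ as follows. Sites in $\sigma$ are open with probability $p$, and all other sites with probability $1/2$. Long edges of length at most $\ell_k$ with both endpoints in $\sigma$ have their usual probabilities, and all other long edges are closed. Let $D_k$ be the supremum over $\sigma$ of the norm of the difference between the laws of the pattern on $B_{10r_k}$ under $\P_{k,\sigma\cup Q_k}$ and $\P_{k,\sigma\setminus Q_k}$. This is the cost of switching one cell.

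A \emph{$k$-arm from $x$} is an open path from $x$ stopped at its first site outside $B_{r_k}(x)$. Under $\P_{k,\sigma}$ it lies in $B_{2r_k}(x)$. Define
\[
u_k=\sup_{\sigma,x}\P_{k,\sigma}(\text{there is a $k$-arm from $x$}),\qquad\chi_k=\sup_{\sigma,x}\sum_{y\in B_{200r_{k+1}}(x)}\P_{k,\sigma}(x\lr y).
\]
The following proposition is the heart of the paper.

\begin{prop}\label{prop:RG}
We can choose $L$, $k_0$, and $\beta_0$, depending only on $\alpha$, so that for every $0<\beta\le\beta_0$ there is a value $p=p_*$ with $|p_*-\frac12|\le\sqrt\beta$ at which, for all $k\ge k_0$, we have $D_k\le C\sqrt\beta\,r_k^{-\kappa}$ and
\begin{equation}\label{eq:armbounds}
u_k\le r_k^{-5/48+\eps},\qquad\chi_k\le r_k^{43/24+3\eps}.
\end{equation}
\end{prop}

When passing from level $k$ to level $k+1$, we call an edge \emph{old} if its length is at most $\ell_k$ and \emph{new} if its length lies in $(\ell_k,\ell_{k+1}]$. The new edges are controlled by
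\[
g_k=\chi_k\sum_{|z|>\ell_k}\beta J(z)\qquad\text{and}\qquad g_k'=|B_{40r_{k+1}}|\,u_{k+1}^2\sum_{|z|>\ell_k}\beta J(z).
\]
By the BK inequality, $g_k'$ bounds the probability that some open new edge touching $B_{40r_{k+1}}$ has disjoint $(k+1)$-arms from its endpoints. The next lemma is where we use $\alpha>43/24$.

\begin{lemma}\label{lem:edges}
Suppose that \eqref{eq:armbounds} holds at level $k\ge k_0$ and that $D_k\le L^{-3}$. Then \eqref{eq:armbounds} holds at level $k+1$, and $g_k,g_k'\le\beta r_k^{-3\kappa}$.
\end{lemma}

\begin{proof}
For large $k_0$ we have $g_k\le C\beta\chi_kr_k^{-\alpha}\le\beta r_k^{-3\kappa}\le1/2$. Cut a simple $(k+1)$-arm at its new edges into segments made of old edges. If there are fewer than $N/2$ new edges, then some segment has endpoints at distance more than $\ell_{k+1}$. In the BK inequality, each segment followed by a new edge contributes a factor $g_k$. Hence
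\[
u_{k+1}\le g_k^{N/2}+2\sup_{\sigma,x}\P_{k,\sigma}\bigl(x\lr B_{\ell_{k+1}}(x)^c\bigr)\le g_k^{N/2}+2u_k\sup_{\sigma,x}\P_{k,\sigma}\bigl(B_{3r_k}(x)\lr B_{\ell_{k+1}}(x)^c\bigr).
\]
To bound the last probability, deactivate one at a time the $k$-cells with centres $y$ for which $B_{10r_k}(y)$ lies in the annulus being crossed. Each switch costs at most $D_k$, and afterwards the bulk of the annulus carries ordinary critical percolation. Thus
\begin{equation}\label{eq:urec}
u_{k+1}\le g_k^{N/2}+2u_k\bigl[\pi_1(20r_k,\ell_{k+1}/2)+CL^2D_k\bigr].
\end{equation}
For large $L$ this is at most $r_k^{-15}+\frac12L^{-5/48+\eps}u_k$ by (P1), which gives the bound on $u_{k+1}$.

A simple path from $x$ to $y$ either stays in $B_{6r_{k+1}}(x)$ or contains disjoint $(k+1)$-arms from $x$ and $y$. Cutting paths of the first kind at their new edges, we get
\begin{equation}\label{eq:chirec}
\chi_{k+1}\le2\chi_k+Cr_{k+2}^2u_{k+1}^2.
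\end{equation}
This gives the bound on $\chi_{k+1}$ for large $k_0$. Finally, $g_k'\le C\beta L^2r_k^{43/24+2\eps-\alpha}\le\beta r_k^{-3\kappa}$.
\end{proof}

Next we define the effective distance from criticality at level $k$. Put the cell $Q_k$ and its neighbours in a uniformly random order, and let $\sigma$ be the union of those that precede $Q_k$. Let $\mu_k$ be the difference between the laws of the pattern on $B_{40r_k}$ under $\P_{k,\sigma\cup Q_k}$ and $\P_{k,\sigma}$, averaged over the order. Let $\nu_k$ be the derivative at $\bP$ of the law of the same pattern with respect to the density of open sites in $Q_k$. Both are rotation-invariant signed measures of total mass zero on sets of pairs in $\partial B_{40r_k}$. They satisfy
\[
\|\mu_k\|\le D_k\qquad\text{and}\qquad\|\nu_k\|\le Cw_k,\qquad\text{where }w_k=r_k^2\pi_4(r_k).
\]
Write $\sT_k=\sT_{40r_k,r_{k+1}}$, and let $a_k$ be the functional given by Proposition~\ref{prop:transfer} with $M=L/40$; the proposition applies for all $k\ge k_0$ if $k_0$ is large. Testing against a crossing event of $B_{r_{k+1}}$ and using (P1) shows that $\|\nu_k\sT_k\|\ge cr_k^2\pi_4(r_{k+1})\ge L^{-5/4-\eps/2}w_k$. Proposition~\ref{prop:transfer} then forces
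\begin{equation}\label{eq:nondeg}
|a_k(\nu_k)|\ge L^{-\eps}w_k
\end{equation}
for large $L$. We define $\lambda_k=a_k(\mu_k)/a_k(\nu_k)$. This is a continuous function of $p$, and $|\lambda_k|w_k\le CL^\eps D_k$. Since $a_k(\mu_k-\lambda_k\nu_k)=0$, Proposition~\ref{prop:transfer} gives
\begin{equation}\label{eq:contract}
\|(\mu_k-\lambda_k\nu_k)\sT_k\|\le CL^{-2-1/13+\eps}D_k.
\end{equation}

\begin{lemma}[One renormalization step]\label{lem:step}
Let $k\ge k_0$ and put $e_k=L^{-1/15}D_k+CL^4D_k^2+4g_k'$. Then
\[
D_{k+1}\le C|\lambda_k|w_{k+1}+e_k\qquad\text{and}\qquad|\lambda_{k+1}-\lambda_k|\,w_{k+1}\le CL^\eps e_k.
\]
\end{lemma}

\begin{proof}
Let $t\in\{10,40\}$, let $\sigma$ be a union of $(k+1)$-cells other than $Q_{k+1}$, and let $f$ be a function of the pattern on $B_{tr_{k+1}}$ with $|f|\le1$. We estimate
\[
\Delta=\E_{k+1,\sigma\cup Q_{k+1}}f-\E_{k+1,\sigma}f.
\]

\emph{Step 1: removing the new edges.} Close every new edge that touches $B_{(t-4)r_{k+1}}$. The pattern changes only if one of these edges was open and had disjoint $(k+1)$-arms from its endpoints. So $\Delta$ changes by at most $4g_k'$. Call a $k$-cell \emph{free} if its centre lies in $B_{(t-5)r_{k+1}}$. For a set $S$ of free cells, let $F(S)$ be the expectation of $f$ in the modified model when the active free cells are those in $S$ and the remaining cells are as in $\sigma$. The variables of the ball of radius $10r_k$ about the centre of a free cell are now distributed as in a level-$k$ hybrid.

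\emph{Step 2: linearization.} Write $\nabla_QF(S)=F(S\cup\{Q\})-F(S\setminus\{Q\})$. Let $Q$ and $Q'$ be free cells that are not neighbours. The patterns on their two balls of radius $10r_k$ are independent of each other and of the remaining variables, and together these three objects determine $f$. Switching $Q$ changes only the law of the first pattern, and switching $Q'$ only that of the second. Therefore
\[
|\nabla_Q\nabla_{Q'}F|\le D_k^2.
\]
Activate the $L^2$ cells of $Q_{k+1}$ in a uniformly random order, and let $S_Q$ be the set of neighbours of $Q$ that are active just before $Q$ is. In the increment due to $Q$ we may deactivate the $O(L^2)$ free cells that are not its neighbours, at a cost of $D_k^2$ each. Averaging over the order gives
\begin{equation}\label{eq:linear}
\Bigl|\Delta-\sum_{Q\subset Q_{k+1}}\E\,\nabla_QF(S_Q)\Bigr|\le CL^4D_k^2+4g_k'.
\end{equation}

\emph{Step 3: contraction.} Let $\P'$ be the modified model with no free cell active. Let $\nu'(f)$ be the derivative of $\E'f$ with respect to the density of open sites in $Q_{k+1}$. A site matters only if it has four arms to distance $r_{k+1}$, so $|\nu'(f)|\le Cw_{k+1}$. For $Q\subset Q_{k+1}$ with centre $x$, let $f_Q(\xi)$ be the $\P'$-expectation of $f$ when the pattern on $B_{r_{k+1}}(x)$ is replaced by $x+\xi$. Then
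\[
\nu'(f)=\sum_Q\nu_k\sT_k(f_Q)\qquad\text{and}\qquad\E\,\nabla_QF(S_Q)=\mu_Q\sT_k(f_Q),
\]
where $\mu_Q$ has total mass zero and norm at most $D_k$. If all neighbours of $Q$ lie in $Q_{k+1}$, then $\mu_Q=\mu_k$ and we use \eqref{eq:contract}. For the other $O(L)$ cells we use \eqref{eq:crude}. This gives
\[
\Bigl|\sum_Q\E\,\nabla_QF(S_Q)-\lambda_k\nu'(f)\Bigr|\le C\bigl(L^2\cdot L^{-2-1/13+\eps}+L\cdot L^{-5/4+2\eps}\bigr)D_k\le L^{-1/15}D_k
\]
for large $L$. Together with \eqref{eq:linear}, this shows that $|\Delta-\lambda_k\nu'(f)|\le e_k$.

Taking $t=10$ proves the first claim. Now take $t=40$, and let $\sigma$ be the random set in the definition of $\mu_{k+1}$. All its $k$-cells are free, so $\P'=\bP$ and $\nu'=\nu_{k+1}$. Hence $\|\mu_{k+1}-\lambda_k\nu_{k+1}\|\le e_k$. Applying $a_{k+1}$ and using \eqref{eq:nondeg} proves the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RG}]
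Put $\delta_k=\sqrt\beta\,r_k^{-\kappa}$. We construct nested closed intervals $\mathcal I_k$, for $k\ge k_0$, with two properties. First, for $p\in\mathcal I_k$ the bounds \eqref{eq:armbounds} hold at level $k$ and
\begin{equation}\label{eq:induction}
D_k\le C_1\delta_k,\qquad|\lambda_k|w_{k+1}\le\delta_{k+1},
\end{equation}
where $C_1$ is a large constant independent of $L$. Second, $\lambda_kw_{k+1}$ takes the values $-\delta_{k+1}$ and $\delta_{k+1}$ at the two ends of $\mathcal I_k$. Note that $w_{k+1}\ge2w_k$ for large $L$, and $w_{k_0}\ge1$ for large $k_0$, by (P1).

To start, consider the values of $p$ with $|p-\frac12|w_{k_0}\le\delta_{k_0}$. In this paragraph, implicit constants may depend on $L$ and $k_0$. Every level-$k_0$ hybrid can be coupled to agree with $\bP$ on the variables of a given ball of radius $300r_{k_0+1}$ with probability $1-O(\sqrt\beta)$. It follows that
\[
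u_{k_0}\le\pi_1(r_{k_0})+O(\sqrt\beta),\qquad\chi_{k_0}\le\sum_{|y|\le200r_{k_0+1}}\pi_1(|y|/3)^2+O(\sqrt\beta),
\]
so \eqref{eq:armbounds} holds at level $k_0$ for large $k_0$ and small $\beta$. The laws of the patterns are polynomials in boundedly many site and edge probabilities, and $(p-\frac12)^2\le\beta$. Taylor expansion therefore gives $D_{k_0}\le C|p-\frac12|w_{k_0}+O(\beta)$ and $\lambda_{k_0}=p-\frac12+O(\beta)$. Since $\beta=o(\delta_{k_0})$ as $\beta\to0$, a suitable $\mathcal I_{k_0}$ exists by the intermediate value theorem.

Given $\mathcal I_k$, Lemma~\ref{lem:edges} applies on it when $\beta$ is small. It gives \eqref{eq:armbounds} at level $k+1$, and
\[
e_k\le\bigl(C_1L^{-1/15}+CC_1^2L^4\sqrt\beta+4\sqrt\beta\bigr)L^\kappa\delta_{k+1}.
\]
Since $\kappa+\eps<1/15$, taking $L$ large and then $\beta_0$ small ensures that $CL^\eps e_k\le\delta_{k+1}/2$. Lemma~\ref{lem:step} now gives $D_{k+1}\le C_1\delta_{k+1}$ and $|\lambda_{k+1}-\lambda_k|w_{k+1}\le\delta_{k+1}/2$ on $\mathcal I_k$. In particular, $\lambda_{k+1}w_{k+2}$ is at most $-\delta_{k+2}$ at one end of $\mathcal I_k$ and at least $\delta_{k+2}$ at the other. By continuity there is a suitable $\mathcal I_{k+1}\subset\mathcal I_k$. Any $p_*\in\bigcap_k\mathcal I_k$ has the required properties.
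\end{proof}

\subsection{Pointwise bounds on the two-point function}\label{sec:twopoint}

In this section and the next we write $\P=\P_{p_*,\beta}$ and allow constants to depend on $L$ and $k_0$. Once we know that $p_*=p_c(\beta)$, the following proposition gives item 1 of Theorem~\ref{thm:main}, by (P1) and after decreasing $\beta_0$.

\begin{prop}\label{prop:twopoint}
$|\P(0\lr x)-\bP(0\lr x)|\le C\sqrt\beta\,\pi_1(|x|)^2$ for every $x\in\T$.
\end{prop}

\begin{proof}
Let $\sigma_k$ be the union of the $k$-cells with centres within $30r_k$ of $\{0,x\}$, and let $\tau_k=\P_{k,\sigma_k}(0\lr x)$. Then $\tau_k\to\P(0\lr x)$, since every finite path is eventually available and $\tau_k\le\P(0\lr x)+u_k$.

Put $\Pi_k=\pi_1(40r_{k+1},|x|/3)^2$ if $|x|\ge200r_{k+1}$, and $\Pi_k=1$ otherwise. In the first case, when the active set lies in $\sigma_{k+1}$, any path from $0$ to $x$ crosses two annuli of ordinary critical percolation, one around each point. This has probability $\Pi_k$ and is independent of everything within distance $35r_{k+1}$ of $\{0,x\}$. In both cases (P1) gives
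\begin{equation}\label{eq:Pi}
\Pi_k\le Cr_k^{5/24+\eps}\pi_1(|x|)^2.
\end{equation}
The measures $\P_{k_0,\sigma_{k_0}}$ and $\bP$ differ by $O(\sqrt\beta)$ on boundedly many variables, so $|\tau_{k_0}-\bP(0\lr x)|\le C\sqrt\beta\,\Pi_{k_0}$. We compare $\tau_{k+1}$ with $\tau_k$ in two stages.

First close the new edges, passing from $\P_{k+1,\sigma_{k+1}}$ to $\P_{k,\sigma_{k+1}}$. We must bound the probability that some simple open path from $0$ to $x$ uses a new edge. All such edges lie within $31r_{k+1}$ of $\{0,x\}$. Let $W=B_{35r_{k+1}}\cup B_{35r_{k+1}}(x)$. There are three cases, and we apply the BK inequality in each.
\begin{itemize}
\item The path stays in $W$, which forces $\Pi_k=1$. Cutting it at its first new edge gives the bound $\chi_k\cdot\beta\ell_k^{-2-\alpha}\cdot\chi_{k+1}$.
\item The path leaves $W$, and uses a new edge before its first visit to $W^c$ or after its last. In the former case it contains an old path from $0$ to a new edge, a $(k+1)$-arm from the other end of that edge, and a $(k+1)$-arm from $x$, all disjoint. The latter case is symmetric. This gives the bound $2g_ku_{k+1}^2\Pi_k$.
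\item The path uses a new edge between two visits to $W^c$. There are then disjoint $(k+1)$-arms from $0$, from $x$, and from both ends of the edge. This gives the bound $2g_k'u_{k+1}^2\Pi_k$.
\end{itemize}
By \eqref{eq:armbounds} and Lemma~\ref{lem:edges}, each bound is at most $C\beta r_k^{-5/24-2\kappa}\Pi_k$.

Next deactivate the $O(L^2)$ $k$-cells of $\sigma_{k+1}\setminus\sigma_k$ one at a time. The ball of radius $10r_k$ about the centre of such a cell is at distance more than $20r_k$ from $0$ and $x$. Given the other variables, the event $\{0\lr x\}$ depends on the pattern on this ball only if there are disjoint $k$-arms from $0$ and $x$, together with the crossings counted by $\Pi_k$. So each switch costs at most $D_ku_k^2\Pi_k$.

Combining the two stages with \eqref{eq:Pi}, we get $|\tau_{k+1}-\tau_k|\le C\sqrt\beta\,r_k^{-\kappa+3\eps}\pi_1(|x|)^2$. Summing over $k\ge k_0$ completes the proof.
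\end{proof}

\subsection{Volume, radius, and crossing probabilities}\label{sec:volume}

We first remove the fixed loss $\eps$ from \eqref{eq:armbounds}. Fix $i\ge1$ and repeat the proof of \eqref{eq:urec} with level $k+i$ in place of $k+1$, calling an edge new if its length lies in $(\ell_k,\ell_{k+i}]$. The factor $g_k$ is replaced by $\chi_{k+i-1}\sum_{|z|>\ell_k}\beta J(z)=O_i(r_k^{-3\kappa})$, so for large $k$
\[
u_{k+i}\le O_i(r_k^{-15})+2u_k\bigl[\pi_1(20r_k,\ell_{k+i}/2)+O_i(D_k)\bigr].
\]
Since $D_k\to0$ and $i$ is arbitrary, (P1) and \eqref{eq:chirec} imply that
\begin{equation}\label{eq:sharp}
u_k\le r_k^{-5/48+o(1)}\qquad\text{and}\qquad\chi_k\le r_k^{43/24+o(1)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Upper bound on the volume.} Cut each simple open path from $0$ at its edges of length more than $\ell_k$. By the BK inequality, the probability that some segment of some such path contains a $k$-arm from its starting point is at most $\sum_{j\ge0}g_k^ju_k\le2u_k$. The expected number of sites reached by paths with no such segment is at most $2\chi_k$. Hence $\P(|K|\ge n)\le2u_k+2\chi_k/n$. Choosing $r_k\asymp n^{48/91}$ and using \eqref{eq:sharp} gives
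\begin{equation}\label{eq:volume}
\P(|K|\ge n)\le n^{-5/91+o(1)}.
\end{equation}

\emph{Criticality.} By \eqref{eq:volume} we have $p_*\le p_c(\beta)$. Proposition~\ref{prop:twopoint} gives $\E|K|=\infty$, so $p_*\ge p_c(\beta)$ by Lemma~\ref{lem:sharp}. Thus $p_*=p_c(\beta)$, and item 1 follows.

\emph{Lower bound on the volume.} Fix a small $\gamma>0$, and put $m=\lceil R^{91/48+\gamma}\rceil$ and $n=R^{91/48-\gamma}$. Let $M_R$ be the largest number of sites that a cluster has in $B_R$. By Markov's inequality and \eqref{eq:volume}, $\P(M_R\ge m)\le|B_R|\,\P(|K|\ge m)/m\le R^{-\gamma}$ for large $R$. Lemma~\ref{lem:tight} improves this to
\begin{equation}\label{eq:max}
\P(M_R\ge C_\gamma m)\le R^{-10}.
\end{equation}
By item 1,
\[
R^{43/24+o(1)}=\E|K\cap B_R|\le\E\min\{|K|,n\}+C_\gamma m\,\P(|K|\ge n)+1.
\]
The first term on the right is at most $n^{86/91+o(1)}$, which is negligible. So $\P(|K|\ge n)\ge R^{-5/48-\gamma-o(1)}$, and letting $\gamma\to0$ proves item 2.

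\emph{Crossings.} The events in item 3 increase with the permitted step length, and $R/\log R$ lies between two consecutive values of $\ell_k$. It therefore suffices to prove convergence under $\P_{k,\T}$ whenever $r_k\asymp R/\log R$. Choose $C$ so that the dilated quads lie well inside $B_{CR}$. Deactivate the $O(\log^2R)$ cells that meet $B_{CR}$ in a bounded number of rounds, with no two neighbours in the same round. In each round, couple the configurations before and after so that they agree off the variables of the balls of radius $10r_k$ about the switched cells, and so that the pattern on each ball agrees with probability at least $1-D_k$. The total probability of a disagreement is $O(D_k\log^2R)=o(1)$.

When all patterns agree, any open path in either configuration can be trimmed at its ends and rerouted inside the balls to give an open path in the other, at uniform distance $O(r_k)=o(R)$ after reparameterization. The final configuration has law $\bP$ in $B_{CR}$. So with high probability each crossing event under $\P_{k,\T}$ lies between the crossing events under $\bP$ of two arbitrarily small perturbations of the quad. Item 3 now follows from (P2).
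\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Here $\alpha$ has its original value. Choose $k$ with $r_k\le R<r_{k+1}$, and let $K'\subset K$ be the cluster of $0$ formed by edges of length at most $\ell_k$. If $K\not\subset B_R$, then either $K'$ contains a $k$-arm from $0$ or an open edge longer than $\ell_k$ touches $K'$. By \eqref{eq:sharp} and \eqref{eq:volume},
\[
\P(K\not\subset B_R)\le u_k+\E\min\{1,CR^{-\alpha}|K'|\}\le R^{-5/48+o(1)}+R^{-5\alpha/91+o(1)}.
\]
Conversely, \eqref{eq:max} gives $\P(K\not\subset B_R)\ge\P(|K|\ge C_\gamma m)-R^{-10}$ for every small $\gamma$, so $\P(K\not\subset B_R)\ge R^{-5/48-o(1)}$. Now let $\alpha\le91/48$. If $|K|\ge R^\alpha$, then either $K\not\subset B_R$ or the cluster of $0$ in $B_R$ has at least $R^\alpha$ sites. Given such a cluster, each site of $B_{3R}\setminus B_{2R}$ is independently open and joined to it with probability at least $c\beta R^{-2}$. Hence $\P(K\not\subset B_R)\ge c\beta\,\P(|K|\ge R^\alpha)=R^{-5\alpha/91+o(1)}$.
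\end{proof}

\subsection{Below the crossover}\label{sec:below}

We follow the strategy of \cite{H22}, using a translation-covariant way of deleting edges in place of the hierarchical decomposition used there.

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Connection probabilities are left-continuous in $p$, so it suffices to prove the bound uniformly in $p\in[p_c/2,p_c)$. For these values $\E|K|<\infty$ by Lemma~\ref{lem:sharp}. For a ball $B$, let $\omega_B$ be the configuration obtained by closing every long edge $e$ with $\diam(B\cup e)\le4|e|$, where $|e|$ is the length of $e$. Then $\omega_B\subset\omega_{B'}$ whenever $B\subset B'$. Let $X_R=\sum_{\mathcal C}|\mathcal C\cap B_R|^2$, where $\mathcal C$ ranges over the clusters of $\omega_{B_R}$, and let $S_R=\E X_R$. Fix $0<\eps<(2-\alpha)/4$, and put $\gamma=\eps/10$ and $\delta=\gamma\eps$. Call $R$ \emph{bad} if there are integers $n,m$ with $nm^2\ge R^{2+\alpha+\eps}$ such that, with probability at least $R^{-\delta}$, there are $n$ clusters of $\omega_{B_R}$ each having at least $m$ sites in $B_R$.

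\emph{Step 1: no large $R$ is bad.} Suppose that $R$ is bad and put $R'=R^{1+\gamma}$. Place $N\asymp R^{2\gamma}$ translates of $B_R$ in $B_{R'/5}$ at mutual distances at least $2R$. With probability at least $R^{-\delta}/2$, at least $NR^{-\delta}/2$ of them contain $n$ clusters as above. Consider two such balls $B$ and $B'$. The edges between them are closed in both $\omega_B$ and $\omega_{B'}$, so their states are independent of these two configurations, and they are retained in $\omega_{B_{R'}}$. They join the $n+n$ clusters in a random bipartite graph with edge probabilities at least
\[
1-\exp\bigl(-cm^2(R')^{-2-\alpha}\bigr)\ge1-\exp(-R^{\eps/2}/n).
\]
Any set of $j\le n$ vertices of this graph has at least $jn/2$ potential edges to its complement. Since $n\le|B_R|$, a union bound shows that the graph is connected except with probability $\exp(-R^{\eps/2}/4)$.

Taking a union bound over pairs of balls, we find that with probability at least $R^{-\delta}/3\ge(R')^{-\delta}$ some cluster of $\omega_{B_{R'}}$ has at least $m'=\lceil nmNR^{-\delta}/2\rceil$ sites in $B_{R'}$. Moreover $(m')^2\ge cR^{2+\alpha+\eps+4\gamma-2\delta}\ge(R')^{2+\alpha+\eps}$. So $R'$ is bad, provided that $R$ exceeds a constant independent of $p$. Iterating gives arbitrarily large bad scales. This is impossible, since $\E|K|\ge cR^{\alpha+\eps-\delta}$ whenever $R$ is bad.

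\emph{Step 2: $S_R\le R^{2+\alpha+2\eps}$ for large $R$.} Suppose not, and let $M=\max_{\mathcal C}|\mathcal C\cap B_R|$. The BK inequality gives $\E X_R^2\le S_R^2+\E[M^2X_R]$. If $\P(M^2>S_R)\le R^{-9}$, then $\E X_R^2\le3S_R^2$, and so $\P(X_R\ge S_R/2)\ge1/12$ by the Paley--Zygmund inequality. Otherwise, Lemma~\ref{lem:tight} with a large fixed $k$ gives $\P(M^2\ge cS_R)\ge R^{-\delta/2}$. In both cases $\P(X_R\ge cS_R)\ge R^{-\delta/2}$. On this event, sorting the clusters by dyadic size gives powers of two $n,m$ with $nm^2\ge cS_R/\log R$ and $n$ clusters with at least $m$ sites in $B_R$. There are $O(\log^2R)$ possible pairs $(n,m)$, so $R$ is bad. This contradicts Step 1.

\emph{Step 3: restoring the edges.} For $x\in B_s$, translate by each $z\in B_s$ and use $\omega_{B_s(z)}\subset\omega_{B_{2s}}$ to obtain
\[
\sum_{y\in B_s}\P(x\lr y\text{ in }\omega_{B_s})\le S_{2s}/|B_s|\le Cs^{\alpha+2\eps}.
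\]
Let $\omega^s$ be obtained from $\omega_{B_R}$ by restoring the deleted edges of length at most $s$. Then $\omega^{R/4}=\omega_{B_R}$, and $\omega^s$ increases to the full configuration as $s\to\infty$. For $s\ge R/4$ we have $\omega^{2s}\subset\omega_{B_{8s}}$, and the edges of $\omega^{2s}\setminus\omega^s$ lie in $B_{8s}$ and have length more than $s$. By the BK inequality, two given sites of $B_R$ are connected in $\omega^{2s}$ but not in $\omega^s$ with probability at most $Cs^{-2-\alpha}(s^{\alpha+2\eps})^2$. Summing over $s=2^jR/4$ with $j\ge0$ gives
\[
\sum_{x,y\in B_R}\P(x\lr y)\le S_R+CR^4\cdot R^{-2+\alpha+4\eps}\le CR^{2+\alpha+4\eps}.
\]
The theorem follows by translation invariance, since $\eps$ was arbitrary.
\end{proof}

\end{document}
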